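\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\lip}{\mathrm{lip}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hm}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmax}{\lambda_{\max}}

\title{Ricci flow as the smallest super-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a comparison principle for the Ricci flow. For a time that depends only on its dimension and curvature, a Ricci flow on a closed manifold has the least volume among all super-Ricci flows with the same initial metric, and it is the only flow with this property. The competitors may be non-smooth, and no sign condition on the curvature is needed. This characterizes Ricci flow, up to its first singular time, by a minimum principle that involves no derivative of the metric. The restriction on time cannot be removed in general. It is not needed for flows of nonnegative sectional curvature or, among smooth competitors, for hyperbolic manifolds.
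\end{abstract}

\section{Introduction and main results}

A family of Riemannian metrics is a super-Ricci flow if $\partial_tg_t\geq-2\Ric_{g_t}$. This inequality can be read off from the heat flow $P_{t,s}$. McCann and Topping \cite{MT} showed that it is equivalent to the contraction of Kantorovich distances, and proposed to single out weak Ricci flows among the supersolutions by an extremal property. Sturm \cite{St18} extended the notion of super-Ricci flow to time-dependent metric measure spaces. Kopfer and Sturm \cite{KS18} characterized it in that setting by the gradient estimate
\[
\Gamma_t(P_{t,s}u)\leq P_{t,s}(\Gamma_su),
\]
and Kopfer \cite{Ko} added stronger gradient estimates and contracting couplings of Brownian motions.

For a scalar parabolic equation, a theory of supersolutions also describes the solution: by the comparison principle it is the smallest supersolution with the given initial value. The Ricci flow is a system, and the corresponding statement about distances is false even up to diffeomorphisms, see Example \ref{ex:dist}. In this paper we show that a comparison principle does hold for volumes.

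Throughout, $(M,g_t)_{t\in[0,T]}$ is a smooth Ricci flow on a closed connected manifold of dimension $n\geq2$. Its volume measure is $\vol_t$ and its heat flow is $Q_{t,s}$. Let $\kappa_\pm(t)$ be the least nonnegative numbers with $-\kappa_-(t)\leq\sec_{g_t}\leq\kappa_+(t)$, and put
\[
\theta(t):=8\int_0^t\kappa_-(s)\exp\Big(4n\int_s^t\kappa_+(r)\,dr\Big)ds .
\]
Our assumption on the length of the time interval is
\begin{equation}\label{eq:time}
n\,\theta(T)\leq1 .
\end{equation}
It holds if $|\sec_{g_t}|\leq\kappa$ and $n\kappa T\leq 1/10$. It holds for every $T$ if $\sec_{g_t}\geq0$ on $[0,T]$.

We compare $(M,g_t)$ with \emph{generalized super-Ricci flows} $(X,d_t,P_{t,s})$. These are families of geodesic distances on a compact space, together with a Markov propagator that satisfies the two local Poincar\'e inequalities (Definition \ref{def:srf}). The class contains the smooth super-Ricci flows on closed manifolds, weighted or not, and the compact super-Ricci flows of \cite{KS18,Ko}. It requires no reference measure, no Lipschitz dependence on time, and no bound on the curvature or dimension of the time slices. We write $\Hm^n_t$ for the $n$-dimensional Hausdorff measure of $d_t$. A continuous map $X\to M$ is called \emph{essential} if every map homotopic to it is onto. Homeomorphisms are essential, since their degree mod $2$ is one.

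\begin{thm}\label{thm:A}
Assume \eqref{eq:time}. Let $(X,d_t,P_{t,s})$ be a generalized super-Ricci flow on $[0,T]$, and let $F_0\colon(X,d_0)\to(M,g_0)$ be essential and $1$-Lipschitz, for instance an isometry. Then
\begin{equation}\label{eq:main}
\Hm^n_t(X)\geq\vol_t(M)\qquad\text{for all }t\in[0,T].
\end{equation}
Suppose that $X$ is a topological $n$-manifold and that equality holds for a dense set of times. Then $F_0$ extends to a continuous family of isometries $F_t\colon(X,d_t)\to(M,g_t)$ with
\begin{equation}\label{eq:intertwine}
P_{t,s}(\varphi\circ F_s)=(Q_{t,s}\varphi)\circ F_t\qquad\text{for all }s\leq t,\ \varphi\in\mathcal C(M).
\end{equation}
\end{thm}

Thus, up to isomorphism, the Ricci flow is the unique minimizer of the space-time volume $\int_0^T\Hm^n_t(X)\,dt$ among all generalized super-Ricci flows that start from $(M,g_0)$. The main point is that $T$ does not depend on the competitor. A competitor may expand at once to a metric of arbitrarily large curvature, and then use this curvature to shrink. The theorem says that it never gets ahead of the Ricci flow before time $T$.

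By iteration we obtain a characterization that is valid as long as the smooth flow exists.

\begin{thm}\label{thm:B}
Let $(M,g_t)_{t\in[0,T]}$ be any Ricci flow as above, not necessarily satisfying \eqref{eq:time}. For a generalized super-Ricci flow with $(X,d_0)$ isometric to $(M,g_0)$ the following are equivalent:
\begin{enumerate}
\item[i)] $\Hm^n_t(X)\leq\vol_t(M)$ for a.e.\ $t\in[0,T]$,
\item[ii)] there is a continuous family of isometries $F_t\colon(X,d_t)\to(M,g_t)$ satisfying \eqref{eq:intertwine}.
\end{enumerate}
\end{thm}

Both results come from a pointwise gradient estimate for maps. It is stated in terms of \emph{Gram bounds} (Definition \ref{def:gram}). A Gram bound for $F\colon X\to M$ is a field $A$ of nonnegative symmetric endomorphisms of $TM$ along $F$. In the smooth case the condition on it is $dF\,dF^*\leq A$, so that $\tr A$ bounds the energy density and $\sqrt{\det A}$ bounds the Jacobian.

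\begin{thm}\label{thm:C}
Assume \eqref{eq:time}. Let $(X,d_t,P_{t,s})$ be a generalized super-Ricci flow, and let $F_0\colon(X,d_0)\to(M,g_0)$ be $1$-Lipschitz. For every $\eps>0$ the map $F_0$ extends to a continuous family $F_t\colon(X,d_t)\to(M,g_t)$ with Gram bounds $A_t$ such that
\begin{equation}\label{eq:cone}
\tr A_t\leq n+\eps,\qquad\lmax(A_t)\leq1+\theta(t)\,(n-\tr A_t)+\eps
\end{equation}
everywhere. If $\sec_{g_t}\geq0$ for all $t$, then $F_0$ extends to a continuous family of $1$-Lipschitz maps.
\end{thm}

So the maps may stretch some directions, but only in proportion to their total contraction. Formally they solve the harmonic map heat flow, and \eqref{eq:cone} with $\eps=0$ describes a family of convex sets that is preserved by the reaction term in the evolution of $dF\,dF^*$.

Condition \eqref{eq:time} fails for large times on hyperbolic manifolds. There a different argument applies, based on the volume entropy $h$ of the universal cover.

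\begin{thm}\label{thm:D}
Every smooth super-Ricci flow $\tilde g_t$ on a closed connected $n$-manifold satisfies
\begin{equation}\label{eq:entropy}
h(\tilde g_t)^2\leq\frac{h(\tilde g_0)^2}{1+\frac{2t}{n-1}h(\tilde g_0)^2}.
\end{equation}
In particular, if $g_0$ is hyperbolic and $\tilde g_0\geq g_0$, then $\vol(M,\tilde g_t)\geq\vol(M,g_t)$ for as long as $\tilde g_t$ exists.
\end{thm}

Estimate \eqref{eq:entropy} is an equality for the hyperbolic Ricci flow $g_t=(1+2(n-1)t)g_0$. The following examples show the scope of the results and their limits.

\begin{ex}
Two Ricci flows: If $\tilde g_t$ is a second Ricci flow on $M$ with $\tilde g_0\geq g_0$, then $\vol(M,\tilde g_t)\geq\vol(M,g_t)$ whenever both exist and $n\theta(t)\leq1$. The curvature of $\tilde g_t$ plays no role.
\end{ex}

\begin{ex}
Nonnegative curvature: Let $g_0$ have nonnegative curvature operator. This condition is preserved \cite{Ham}, so Theorems \ref{thm:A} and \ref{thm:C} hold on the whole interval of existence. For instance, every generalized super-Ricci flow starting from the unit sphere satisfies $\Hm^n_t(X)\geq(1-2(n-1)t)^{n/2}\,\vol(S^n)$ for $t<1/(2(n-1))$.
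\end{ex}

\begin{ex}\label{ex:dist}
Distances cannot be compared: Let $(M,g_0)$ be an oriented hyperbolic surface. Near a simple closed geodesic $\gamma$ of length $\ell$ we have $g_0=dr^2+\cosh^2r\,dy^2$. Put $q=\chi(r)\,dr^2$, where $\chi\geq0$ is supported in the collar and $\chi=3$ near $0$. Then $g_0+q$ has curvature $-1/4$ near $\gamma$. Let $C$ bound the absolute value of the curvature of $g_0+\lambda q$ for $\lambda\in[0,1]$. The metrics $e^{2Ct}(g_0+\frac t\eps q)$, $t\leq\eps$, form a super-Ricci flow, which we continue by the Ricci flow. As $\eps\to0$ the length of $\gamma$ at time $t$ tends to $(1+t/4+O(t^2))\ell$. In $(M,g_t)$ every curve homotopic to $\gamma$ has length at least $(1+2t)^{1/2}\ell$. So for $\eps\ll t\ll1$ no $1$-Lipschitz map to $(M,g_t)$ is homotopic to the identity.
\end{ex}

\begin{ex}
Time has to be restricted: Catanese and LeBrun \cite{CL} found a closed $8$-manifold with Einstein metrics $g^-$ and $g^+$ of negative and positive scalar curvature. Scale them so that $g^+\geq g^-$. For large $C$ the metrics $e^{2Ct}((1-t)g^-+tg^+)$, $t\in[0,1]$, form a super-Ricci flow. Continued by the Ricci flow, it loses all its volume in finite time. The Ricci flow from $g^-$ expands forever.
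\end{ex}

We comment on earlier work.

Several synthetic conditions are known that distinguish Ricci flows among super-Ricci flows. Haslhofer and Naber \cite{HN} use gradient estimates on path space. Sturm \cite{St18} and Erbar, Li and Schultz \cite{ELS} reverse the defining inequalities asymptotically at small scales. Flaim, Hupp and Sturm \cite{FHS} call a super-Ricci flow minimal if the initial slope of a Gaussian volume functional has the appropriate sign, and Lakzian \cite{La} uses a saturation condition. The conditions in \cite{St18,ELS,FHS,La} express infinitesimally that $\partial_tg+2\Ric$ vanishes. Theorem \ref{thm:A} instead compares different flows over a fixed time interval. We do not construct flows through singularities: the competitors may be singular, but the reference flow is smooth.

The closest predecessor of Theorem \ref{thm:C} is due to Lee and Tam \cite{LT}. They bound the Lipschitz constant of the harmonic map heat flow from a smooth super-Ricci flow into a fixed manifold by the tensor maximum principle. For Einstein targets with $\sec\geq0$ their estimate is the smooth case of the last assertion of Theorem \ref{thm:C}. Flower \cite{Fl} and Flower, Lee and Schulze \cite{FLS} evolve almost distance decreasing maps between two Ricci flows in order to prove uniqueness from singular initial data. Invariant convex sets for systems go back to Hamilton \cite{Ham}. The new ingredient here is the family \eqref{eq:cone}, which keeps the sharp bound $\tr A\leq n$ for curvature of any sign. We build the maps by iterating Riemannian centers of mass \cite{Kar}, as Jost \cite{Jo} and Sturm \cite{St05} did for nonpositively curved targets.

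Monotonicity of the entropy along the normalized Ricci flow was proved by Manning \cite{Man} for negatively curved surfaces, and by Butt, Erchenko and Humbert \cite{BEH} near hyperbolic metrics. Estimate \eqref{eq:entropy} concerns the unnormalized flow and needs no curvature assumption.

Section \ref{sec:prelim} introduces generalized super-Ricci flows and Gram bounds. In Section \ref{sec:maps} we construct the comparison maps and prove Theorem \ref{thm:C}. Section \ref{sec:min} contains the proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:D}, and a stability estimate.

\section{Preliminaries}\label{sec:prelim}

We write $\rho_t$ for the distance of $g_t$ and
\[
\lip_tu(x):=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d_t(x,y)}.
\]
On a geodesic space, a function with $\lip_tu\leq L$ everywhere is $L$-Lipschitz. The eigenvalues of a symmetric matrix $a$, in increasing order, are $\lambda_i(a)$. Its operator norm is $\|a\|$, its Hilbert--Schmidt norm is $|a|$, and its positive and negative parts are $a^\pm\geq0$.

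\subsubsection*{Generalized super-Ricci flows}

\begin{Def}\label{def:srf}
A \emph{generalized super-Ricci flow} on $[0,T]$ consists of a compact metrizable space $X$, distances $d_t$ and Markov kernels $p_{t,s}(x,dy)$, $s\leq t$, with the following properties. Here $P_{t,s}u(x)=\int u(y)\,p_{t,s}(x,dy)$.
\begin{enumerate}
\item Each $d_t$ is geodesic and induces the topology of $X$, and $d_t(x,y)$ is continuous in $(t,x,y)$.
\item $P_{s,s}$ is the identity, $P_{t,r}=P_{t,s}P_{s,r}$, and $P_{t,s}u(x)$ is continuous in $(s,t,x)$ for every $u\in\mathcal C(X)$.
\item For $s<t$ and every $d_s$-Lipschitz function $u$ we have, everywhere on $X$,
\begin{equation}\label{eq:poincare}
2(t-s)\,\lip_t(P_{t,s}u)^2\leq P_{t,s}(u^2)-(P_{t,s}u)^2\leq2(t-s)\,P_{t,s}\big(\lip_s(u)^2\big).
\end{equation}
\end{enumerate}
\end{Def}

Smooth super-Ricci flows on closed manifolds, with or without weight, satisfy \eqref{eq:poincare} by Bochner's formula. This applies in particular to $Q_{t,s}$. For $Q_{t,s}$ the left inequality extends to bounded Borel functions by approximation.

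The flows of \cite{KS18,Ko} are families of RCD$(K,N)$-spaces $(X,d_t,e^{-f_t}m)$. The function $\log d_t$ is uniformly Lipschitz in $t$, the function $f$ is bounded and Lipschitz in $(t,x)$, and the gradient estimate from the introduction holds.

\begin{lma}
If $X$ is compact, such a flow is a generalized super-Ricci flow on every compact time interval.
\end{lma}

\begin{proof}
The heat flow has a Markovian kernel that is continuous in all variables for $s<t$ \cite{KS18}. Continuity at $s=t$ follows from the bound $\int d_t(x,y)^2p_{t,s}(x,dy)\leq C(t-s)$ in \cite[Section 3]{Ko}. By \cite[Theorem 2.2]{KS21} the gradient estimate implies \eqref{eq:poincare} $m$-a.e., with $\Gamma$ in place of $\lip^2$. Since $\Gamma_su\leq\lip_s(u)^2$ and the kernel is continuous, the right inequality holds everywhere. On an RCD-space a continuous a.e.\ upper bound for $\Gamma(w)$ bounds $\lip(w)^2$ everywhere \cite[Proposition 3.11]{AGS}. This gives the left inequality.
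\end{proof}

We will need a fourth moment bound. Let $\nu=p_{t,s}(x,\cdot)$ and $\delta=t-s$, and let $u$ be $1$-Lipschitz for $d_s$ with $\int u\,d\nu=0$. Applying \eqref{eq:poincare} to $u$ and to $u^2$ gives $\int u^2d\nu\leq2\delta$ and
\begin{equation}\label{eq:fourth}
\int u^4\,d\nu\leq\Big(\int u^2d\nu\Big)^2+8\delta\int u^2d\nu\leq20\,\delta^2 .
\end{equation}

\subsubsection*{Gram bounds}

\begin{Def}\label{def:gram}
Let $F\colon X\to M$ be continuous. A \emph{Gram bound} for $F$ at time $t$ is a continuous family of nonnegative $g_t$-symmetric endomorphisms $A_x$ of $T_{F(x)}M$, $x\in X$, such that
\[
\lip_t(\varphi\circ F)(x)^2\leq g_t(A_x\nabla\varphi,\nabla\varphi)\qquad\text{for all }x\in X,\ \varphi\in\mathcal C^\infty(M),
\]
where the gradient is taken with respect to $g_t$.
\end{Def}

The identity $I$ is a Gram bound for every $1$-Lipschitz map.

\begin{lma}\label{lem:area}
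Let $A$ be a Gram bound for $F$ at time $t$.
\begin{enumerate}
\item[i)] If $\|A\|\leq L^2$ everywhere, then $F$ is $L$-Lipschitz.
\item[ii)] If $\Hm^n_t(X)<\infty$, then $\vol_t(F(X))\leq\int_X(\frac1n\tr A)^{n/2}\,d\Hm^n_t$.
\end{enumerate}
\end{lma}

\begin{proof}
i) For smooth $\varphi$ the function $\varphi\circ F$ is Lipschitz with constant $L\sup|\nabla\varphi|$. Approximate the functions $\rho_t(p,\cdot)$ by smooth ones.

ii) Fix $\eps>0$ and $x\in X$. Near $p=F(x)$ use the chart $z=(A_x+\eps I)^{-1/2}\exp_p^{-1}$. By continuity of $A$ we have $\lip_t\langle\xi,z\circ F\rangle\leq1+\eps$ near $x$, for all unit vectors $\xi$. Since $d_t$ is geodesic, $z\circ F$ is $(1+\eps)$-Lipschitz on a small ball around $x$. The density of $\vol_t$ in the chart $z$ equals $\det(A_x+\eps I)^{1/2}$ at $p$. Hence
\[
\vol_t(F(E))\leq(1+\eps)^{n+1}\int_E\det(A+\eps I)^{1/2}\,d\Hm^n_t
\]
for all Borel sets $E$ in a neighborhood of $x$. Sum over a finite partition of $X$, let $\eps\to0$, and use $\det A\leq(\frac1n\tr A)^n$.
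\end{proof}

The next lemma describes the convex sets in \eqref{eq:cone}. We call $D(a):=n-\tr a$ the \emph{defect} of a symmetric $n\times n$ matrix $a$.

\begin{lma}\label{lem:cone}
Let $0\leq\vartheta\leq1/n$ and $\eps\geq0$, and suppose that $\lmax(a)\leq1+\vartheta D+\eps$, where $D=D(a)$. Then
\[
D\geq-n\eps,\qquad\tr(I-a)^-\leq n\vartheta D+n\eps,\qquad\tr(I-a)^+\leq2D+2n\eps .
\]
In particular $\|a-I\|\leq2D^++2n\eps$.
\end{lma}

\begin{proof}
From $n-D\leq n\lmax(a)$ we get $(1+n\vartheta)D\geq-n\eps$, so $D\geq-n\eps$. Consequently $\vartheta D+\eps\geq0$. This number bounds each eigenvalue of $a-I$ from above, which gives the second inequality. Finally,
\[
\tr(I-a)^+=D+\tr(I-a)^-\leq2D-(1-n\vartheta)D+n\eps\leq2D+2n\eps.\qedhere
\]
\end{proof}

\section{Barycenter maps and gradient estimates}\label{sec:maps}

Fix a generalized super-Ricci flow. In this section the constants $C$ and $\tau_0$, and those in the $O$-notation, depend only on the smooth flow $(M,g_t)_{t\in[0,T]}$. Their values may change from line to line.

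Choose $r_0>0$ such that $2r_0$ is smaller than the injectivity radius of every $g_t$. Let $\zeta$ be a smooth nondecreasing function on $[0,\infty)$ that equals $r^2/2$ on $[0,r_0]$ and is constant on $[2r_0,\infty)$.

\begin{lma}\label{lem:bary}
Let $F\colon(X,d_s)\to(M,g_s)$ be $2$-Lipschitz and $0\leq\delta:=t-s\leq\tau_0$. For each $x\in X$ the function
\[
U_x(p):=\int\zeta\big(\rho_s(p,F(y))\big)\,p_{t,s}(x,dy)
\]
has a unique minimizer $\mathsf B_{t,s}F(x)\in M$. It is continuous in $(t,x)$, equals $F(x)$ for $t=s$, and satisfies
\begin{equation}\label{eq:moment}
\int\rho_s\big(\mathsf B_{t,s}F(x),F(y)\big)^4\,p_{t,s}(x,dy)\leq C\delta^2 .
\end{equation}
\end{lma}

\begin{proof}
Put $\nu=p_{t,s}(x,\cdot)$. Embed $M$ in a Euclidean space and apply \eqref{eq:fourth} to the components of $F$. This gives $\iint\rho_s(F(y),F(y'))^4\,d\nu\,d\nu\leq C\delta^2$, so there is a point $p_0$ with $\int\rho_s(p_0,F)^4d\nu\leq C\delta^2$. Since $\zeta(\rho_s)$ is comparable to $\rho_s^2$, all minimizers of $U_x$ lie in a ball of radius $C\sqrt\delta$ around $p_0$. The fourth moment bound holds for every center in this ball. The ball is convex, and on it $\nabla^2U_x=I+O(\delta)$. So the minimizer is unique. Continuity follows from uniqueness and the continuity of $U_x(p)$ in $(t,x,p)$.
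\end{proof}

\subsubsection*{One time step}

For a symmetric matrix $c$ put
\[
\mu_s(c):=\kappa_-(s)\tr(I-c)^++\kappa_+(s)\tr(I-c)^- .
\]
The following proposition says that, up to errors, one step averages the Gram bound, possibly decreases it to a matrix $c$, and then multiplies it by $1+2\delta\mu_s(c)$. This factor equals $1$ for $c=I$, and that is where the Ricci flow equation enters.

\begin{Prop}\label{prop:step}
Let $0<\delta=t-s\leq\tau_0$, and let $F$ have a Gram bound $A$ at time $s$ with $\|A\|\leq3$. Then $F':=\mathsf B_{t,s}F$ has a Gram bound $A'$ at time $t$ with the following property. For each $x\in X$ there are nonnegative symmetric matrices $c$ and $a(y)$, $y\in X$, where $a(y)$ is Borel in $y$ and has the same eigenvalues as $A_y$, such that
\begin{align}
c&\leq\bar a+C(\delta\sigma+\delta^{3/2})\,I,\label{eq:step1}\\
\lambda_i(A'_x)&\leq\big(1+2\delta\mu_s(c)+C\delta^{3/2}\big)\,\lambda_i(c),\qquad i=1,\dots,n.\label{eq:step2}
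\end{align}
Here $\nu=p_{t,s}(x,\cdot)$, $\bar a=\int a\,d\nu$ and $\sigma^2=\int|a-\bar a|^2d\nu$. Moreover, for smooth $\varphi$,
\begin{equation}\label{eq:step3}
\big|P_{t,s}(\varphi\circ F)-(\varphi+\delta\Delta_s\varphi)\circ F'\big|\leq C\delta\big(\|A'-I\|+\sqrt\delta\big)\|\varphi\|_{\mathcal C^3}.
\end{equation}
\end{Prop}

\begin{proof}
Unless stated otherwise all geometric quantities refer to $g_s$. For $v\in T_pM$ let $R_v=R(\cdot,v)v$ be the Jacobi operator, so that $-\kappa_-I\leq R_v\leq\kappa_+I$ if $|v|=1$. Let $\cR$ be the linear map on symmetric endomorphisms with $\cR(v\otimes v)=R_v$. Then $\cR(I)=\Ric$. Diagonalizing $c$ shows that
\begin{equation}\label{eq:Rmu}
\cR(I-c)\geq-\mu_s(c)\,I .
\end{equation}

The vector $V(p,q):=-\nabla_p\,\zeta(\rho_s(p,q))\in T_pM$ depends smoothly on $(p,q)$, and equals $\exp_p^{-1}q$ for $\rho_s(p,q)\leq r_0$. Let $\Pi\colon T_qM\to T_pM$ be parallel transport along a minimizing geodesic, chosen in a Borel way. With $v=V(p,q)$ and $\rho=\rho_s(p,q)$, the Taylor expansion of Jacobi fields gives
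\begin{equation}\label{eq:taylor}
\nabla_pV=-I+\tfrac13R_v+O(\rho^3),\qquad d_qV=\big(I+\tfrac16R_v\big)\Pi+O(\rho^3).
\end{equation}
By compactness both formulas hold on all of $M\times M$.

Fix $x$, and put $p=F'(x)$ and $v=v(y)=V(p,F(y))$. Then $\int v\,d\nu=0$, because $p$ minimizes $U_x$. Define
\[
\Sigma:=\frac1{2\delta}\int v\otimes v\,d\nu,\qquad H:=\nabla^2U_x(p).
\]
By \eqref{eq:moment} and \eqref{eq:taylor},
\begin{equation}\label{eq:H}
\|\Sigma\|\leq C,\qquad\int R_v\,d\nu=2\delta\,\cR(\Sigma),\qquad H=I-\tfrac23\delta\,\cR(\Sigma)+O(\delta^{3/2}).
\end{equation}
For $\xi\in T_pM$ the Lipschitz function $u_\xi:=\langle\xi,V(p,F(\cdot))\rangle$ has mean zero and variance $2\delta\langle\Sigma\xi,\xi\rangle$ with respect to $\nu$.

\emph{Step 1: the new Gram bound.} Let $x'\to x$ and $p'=F'(x')$. Expanding the equation $\nabla U_{x'}(p')=0$ around $p$ gives
\[
H\exp_p^{-1}p'=-\nabla U_{x'}(p)+o(\rho_s(p,p')).
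\]
We have $-\langle\xi,\nabla U_{x'}(p)\rangle=P_{t,s}u_\xi(x')$, and by the left inequality in \eqref{eq:poincare}
\[
|P_{t,s}u_\xi(x')|\leq\big(\langle\Sigma\xi,\xi\rangle^{1/2}+o(1)\big)\,d_t(x,x').
\]
Hence $\rho_s(p,p')=O(d_t(x,x'))$. For smooth $\varphi$ we choose $\xi=H^{-1}\nabla\varphi(p)$ and obtain
\[
\lip_t(\varphi\circ F')(x)^2\leq\langle H^{-1}\Sigma H^{-1}\nabla\varphi,\nabla\varphi\rangle .
\]
Write $g_t=g_s(S\,\cdot,\cdot)$. The $g_t$-gradient of $\varphi$ is $S^{-1}\nabla\varphi$. So $A'_x:=H^{-1}\Sigma H^{-1}S$, which is continuous in $x$, is a Gram bound at time $t$. By the Ricci flow equation,
\begin{equation}\label{eq:S}
S=I-2\delta\,\cR(I)+O(\delta^2).
\end{equation}

\emph{Step 2: proof of \eqref{eq:step1}.} Put $a(y)=\Pi A_y\Pi^{-1}$, with $q=F(y)$. We apply the right inequality in \eqref{eq:poincare} to $u_\xi$, and estimate $\lip_su_\xi$ by the Gram bound $A$ and \eqref{eq:taylor}. This yields
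\[
\Sigma\leq\bar a+\tfrac16\int(R_va+aR_v)\,d\nu+C\delta^{3/2}I .
\]
By the Cauchy--Schwarz inequality, \eqref{eq:moment} and \eqref{eq:H},
\[
\int R_va\,d\nu=2\delta\,\cR(\Sigma)\bar a+\int R_v(a-\bar a)\,d\nu=2\delta\,\cR(\Sigma)\bar a+O(\delta\sigma).
\]
With $G:=I+\frac13\delta\,\cR(\Sigma)$ we thus have $\Sigma\leq G\bar aG+C(\delta\sigma+\delta^{3/2})I$. Therefore $c:=G^{-1}\Sigma G^{-1}$ satisfies \eqref{eq:step1}.

\emph{Step 3: proof of \eqref{eq:step2} and \eqref{eq:step3}.} The endomorphism $A'_x$ is similar to $EcE^*$, where $E=S^{1/2}H^{-1}G$. Since $\Sigma=c+O(\delta)$, formulas \eqref{eq:H} and \eqref{eq:S} give
\[
E=I-\delta\,\cR(I)+\tfrac23\delta\,\cR(\Sigma)+\tfrac13\delta\,\cR(\Sigma)+O(\delta^{3/2})=I-\delta\,\cR(I-c)+O(\delta^{3/2}).
\]
By \eqref{eq:Rmu} we get $\|E\|^2\leq1+2\delta\mu_s(c)+C\delta^{3/2}$. Now \eqref{eq:step2} follows from $\lambda_i(EcE^*)\leq\|E\|^2\lambda_i(c)$.

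Finally, Taylor's formula and $\int v\,d\nu=0$ give
\[
\int\varphi\circ F\,d\nu=\varphi(p)+\delta\tr(\Sigma\,\nabla^2\varphi(p))+O(\delta^{3/2})\|\varphi\|_{\mathcal C^3}.
\]
The eigenvalues of $\Sigma$ and of $A'_x$ differ by $O(\delta)$. So $\|\Sigma-I\|\leq\|A'_x-I\|+C\delta$, and \eqref{eq:step3} follows.
\end{proof}

\subsubsection*{Iteration}

From now on assume \eqref{eq:time}, and let $F_0\colon(X,d_0)\to(M,g_0)$ be $1$-Lipschitz. Let $\tau$ be small with $T/\tau\in\mathbb N$, and let $t_k=k\tau$. Starting from $F^\tau_0=F_0$ and $A_0=I$ we define
\[
F^\tau_t:=\mathsf B_{t,t_k}F^\tau_{t_k}\qquad\text{for }t\in(t_k,t_{k+1}],
\]
with the Gram bound $A_t$ given by Proposition \ref{prop:step}. This is possible as long as $\|A_{t_k}\|\leq3$, and the resulting family is continuous in $(t,x)$. Put $e_t:=D(A_t)^++\sqrt\tau$, which is a function on $X$.

\begin{Prop}\label{prop:iter}
For small $\tau$ the maps $F^\tau_t$ are defined for all $t\in[0,T]$, and $\|A_t\|\leq3$. Everywhere on $X$ we have
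\begin{equation}\label{eq:it1}
\lmax(A_t)\leq1+\theta(t)D(A_t)+C\sqrt\tau,\qquad D(A_t)\geq-C\sqrt\tau .
\end{equation}
For each smooth $\varphi$ there is a constant $C_\varphi$ such that for all $t_j\leq t$
\begin{equation}\label{eq:it2}
\big|P_{t,t_j}(\varphi\circ F^\tau_{t_j})-(Q_{t,t_j}\varphi)\circ F^\tau_t\big|\leq C_\varphi\,(t-t_j)\,e_t .
\end{equation}
\end{Prop}

\begin{proof}
Let $s=t_k$, $t\in(t_k,t_{k+1}]$ and $\delta=t-s\leq\tau$, and suppose that $\|A_s\|\leq3$. Fix $x$ and use the notation of Proposition \ref{prop:step}. By \eqref{eq:step1} we have $\|c\|\leq4$.

\emph{Step 1: averaging.} The error $\delta\sigma$ in \eqref{eq:step1} is too large to be summed over all steps. We absorb it by a small strictly convex term. Let $\Psi$ be one of the functions $\tr$ and $\lmax+\theta(s)\tr$. It depends only on the eigenvalues and is convex, nondecreasing and Lipschitz. The function $\Psi_\tau(a):=\Psi(a)+\sqrt\tau|a|^2$ is still nondecreasing on nonnegative matrices. By \eqref{eq:step1} and Jensen's inequality,
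\[
\Psi_\tau(c)\leq\Psi_\tau(\bar a)+C(\tau\sigma+\tau^{3/2})\leq\int\Psi_\tau(a)\,d\nu-\sqrt\tau\,\sigma^2+C(\tau\sigma+\tau^{3/2}).
\]
Since $C\tau\sigma\leq\sqrt\tau\,\sigma^2+C^2\tau^{3/2}$, we conclude that
\begin{equation}\label{eq:average}
\Psi_\tau(c)\leq P_{t,s}\big(\Psi_\tau(A_s)\big)(x)+C\tau^{3/2}.
\end{equation}

\emph{Step 2: proof of \eqref{eq:it1}.} Let $\eps_t$ be the least nonnegative number such that
\[
\lmax(A_t)-\theta(t)D(A_t)+\sqrt\tau|A_t|^2\leq1+\eps_t\quad\text{on }X.
\]
Then $\eps_0=n\sqrt\tau$. The function $\theta$ is nondecreasing, so $n\theta\leq1$ on $[0,T]$. As $D(A_t)\leq n$, the bound $\eps_t\leq1$ implies $\|A_t\|\leq3$.

Assume $\eps_s\leq1$, and abbreviate $\vartheta=\theta(s)$ and $D=D(c)$. By \eqref{eq:average},
\begin{equation}\label{eq:c}
\lmax(c)-\vartheta D+\sqrt\tau|c|^2\leq1+\eps,\qquad\eps:=\eps_s+C\tau^{3/2}.
\end{equation}
Lemma \ref{lem:cone} gives $\mu_s(c)\leq\gamma D+C\eps$, where $\gamma:=2\kappa_-(s)+n\vartheta\kappa_+(s)$. So \eqref{eq:step2} reads $\lambda_i(A_t)\leq(1+\eta)\lambda_i(c)$ at $x$, with
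\begin{equation}\label{eq:eta}
0\leq\eta\leq C\tau,\qquad\eta\leq2\delta\gamma D+C\tau\eps+C\tau^{3/2}.
\end{equation}
By \eqref{eq:c} we have $\lmax(c)+\vartheta\tr c\leq1+n\vartheta+\eps\leq2+\eps$. Therefore
\[
\lmax(A_t)-\vartheta D(A_t)\leq\lmax(c)-\vartheta D+4\delta\gamma D+C\tau\eps+C\tau^{3/2}.
\]
The function $\theta$ was chosen so that $\theta'(s)=4\gamma$. Its derivative is Lipschitz, because $\kappa_\pm$ are. Since $D(A_t)\geq D-C\tau$, we get
\[
(\theta(t)-\vartheta)\,D(A_t)\geq4\delta\gamma D-C\tau^2 .
\]
We subtract the last two inequalities, so that the terms $4\delta\gamma D$ cancel. Adding $\sqrt\tau|A_t|^2\leq\sqrt\tau|c|^2+C\tau^{3/2}$ and using \eqref{eq:c}, we arrive at
\[
\eps_t\leq(1+C\tau)\,\eps_s+C\tau^{3/2}.
\]
There are $T/\tau$ steps. By induction $\eps_t\leq C\sqrt\tau\leq1$ on $[0,T]$ if $\tau$ is small. So the iteration never stops, and \eqref{eq:it1} follows with Lemma \ref{lem:cone}. The same lemma gives
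\begin{equation}\label{eq:AI}
\|A_t-I\|\leq Ce_t .
\end{equation}

\emph{Step 3: the defect controls its past.} Put $\hat D(a):=D(a)-\sqrt\tau|a|^2$. We now know that $\eps\leq C\sqrt\tau$ and $D(c)\geq-C\sqrt\tau$. So \eqref{eq:eta} gives $\eta\leq C\delta\hat D(c)+C\tau^{3/2}$. Using \eqref{eq:average} with $\Psi=\tr$, we find a constant $C_1$ with
\[
\hat D(A_t)(x)\geq(1-C_1\delta)\hat D(c)-C\tau^{3/2}\geq(1-C_1\delta)\,P_{t,s}\big(\hat D(A_s)\big)(x)-C\tau^{3/2}.
\]
We iterate this inequality. The product of the factors $1-C_1\delta$ is at least $e^{-2C_1T}$, and the errors add up to at most $C\sqrt\tau$. Since $e_r=\hat D(A_r)+O(\sqrt\tau)$ by \eqref{eq:it1}, and $e_t\geq\sqrt\tau$, we obtain
\begin{equation}\label{eq:past}
P_{t,t_j}e_{t_j}\leq Ce_t\qquad\text{for all }t_j\leq t\leq T.
\end{equation}

\emph{Step 4: proof of \eqref{eq:it2}.} Now let $t\geq t_j$ be arbitrary. The functions $\varphi_r:=Q_{r,t_j}\varphi$ are bounded in every $\mathcal C^l$, uniformly in $r$ and $t_j$. Let $t_j\leq t_k<t$ and $r=\min\{t_{k+1},t\}$. Then \eqref{eq:step3}, \eqref{eq:AI} and the heat equation give
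\[
\big|P_{r,t_k}(\varphi_{t_k}\circ F^\tau_{t_k})-\varphi_r\circ F^\tau_r\big|\leq C_\varphi\,(r-t_k)\,e_r .
\]
Apply $P_{t,r}$, use \eqref{eq:past} and sum over $k$.
\end{proof}

\begin{lma}\label{lem:limit}
Along a sequence $\tau\to0$ the maps $F^\tau$ converge uniformly on $[0,T]\times X$ to a continuous family of $2$-Lipschitz maps $F_t\colon(X,d_t)\to(M,g_t)$.
\end{lma}

\begin{proof}
Each $F^\tau_t$ is $2$-Lipschitz by Lemma \ref{lem:area}. Since $d_t$ is jointly continuous, all these maps lie in one compact subset of $\mathcal C(X,M)$. On compact subsets of $\mathcal C(X)$ the operators $P_{t,s}$ tend to the identity uniformly as $t-s\to0$. Let $\varphi$ be a component of an embedding of $M$. By \eqref{eq:it2},
\[
|\varphi\circ F^\tau_t-P_{t,t_j}(\varphi\circ F^\tau_{t_j})|\leq C(t-t_j).
\]
Hence there is a modulus of continuity $\omega$, independent of $\tau$, such that $\rho_0(F^\tau_t,F^\tau_s)\leq\omega(|t-s|+\tau)$. The Arzel\`a--Ascoli theorem applies.
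\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For small $\tau$ the family $F^\tau$ satisfies \eqref{eq:cone} by \eqref{eq:it1}. If $\sec\geq0$, then $\theta=0$. In this case $F^\tau_t$ is $(1+C\sqrt\tau)$-Lipschitz, so the limit in Lemma \ref{lem:limit} is $1$-Lipschitz.
\end{proof}

\section{Minimality of Ricci flows}\label{sec:min}

\subsection{Volume estimates}

\begin{Prop}\label{prop:vol}
Under the assumptions of Theorem \ref{thm:A} inequality \eqref{eq:main} holds. If equality holds at time $t$, then $\int e_t\,d\Hm^n_t\to0$ as $\tau\to0$.
\end{Prop}

\begin{proof}
We may assume $\Hm^n_t(X)<\infty$. The map $F^\tau_t$ is homotopic to $F_0$, hence onto. Put $D=D(A_t)$. Since $n\geq2$ and $-C\sqrt\tau\leq D\leq n$, we have $(1-D/n)^{n/2}\leq1-D^+/n+C\sqrt\tau$. Lemma \ref{lem:area} gives
\[
\vol_t(M)+\frac1n\int_XD^+\,d\Hm^n_t\leq(1+C\sqrt\tau)\,\Hm^n_t(X).
\]
Both claims follow as $\tau\to0$.
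\end{proof}

For smooth competitors the excess volume controls the deviation from the Ricci flow linearly, with a constant that depends only on the dimension.

\begin{cor}
In Theorem \ref{thm:A} let $(X,\tilde g_t)$ be a smooth $n$-dimensional super-Ricci flow. For all $t\in[0,T]$ and $\eps>0$ there is a Lipschitz map $F\colon X\to M$ homotopic to $F_0$ such that
\[
\int_X\|F^*g_t-\tilde g_t\|_{\tilde g_t}\,d\vol_{\tilde g_t}\leq2n\big(\vol(X,\tilde g_t)-\vol(M,g_t)\big)+\eps .
\]
\end{cor}

\begin{proof}
Take $F=F^\tau_t$. At points of differentiability $a:=dF\,dF^*\leq A_t$, so $a$ also satisfies \eqref{eq:it1}. The integrand equals $\|a-I\|$, which is at most $2D(a)^++C\sqrt\tau$ by Lemma \ref{lem:cone}. Repeat the previous proof with $a$ in place of $A_t$, using the classical area formula, and choose $\tau$ small.
\end{proof}

\subsection{From equality of volumes to isometries}

\begin{proof}[Proof of Theorem \ref{thm:A}]
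It remains to treat the case of equality. Let $\mathcal T\subset[0,T]$ be the dense set of times at which equality holds, and let $F_t$ be the limit from Lemma \ref{lem:limit}. We write $\Var^P_{t,s}(u)=P_{t,s}(u^2)-(P_{t,s}u)^2$, and define $\Var^Q_{t,s}$ in the same way.

\emph{Step 1: the heat flows are intertwined.} Let $t\in\mathcal T$, $s<t$ and $x\in X$. A nonempty open subset of $X$ has topological dimension $n$, and hence positive $\Hm^n_t$-measure \cite[Chapter VII]{HW}. By Proposition \ref{prop:vol} there are points $x_\tau\to x$ with $e_t(x_\tau)\to0$. Evaluate \eqref{eq:it2} at $x_\tau$, with grid points $t_j\to s$. In the limit we get \eqref{eq:intertwine} for smooth $\varphi$. By continuity it holds for all $s\leq t$ and all continuous $\varphi$. In other words, $F_s$ pushes $p_{t,s}(x,\cdot)$ forward to the heat kernel measure of $M$ based at $(F_t(x),t)$. So \eqref{eq:intertwine} holds for bounded Borel functions as well.

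\emph{Step 2: $F_t$ is $1$-Lipschitz.} Let $s<t$ and let $\varphi$ be smooth. We use the left inequality of \eqref{eq:poincare} on $X$ and the right one on $M$:
\[
\lip_t\big((Q_{t,s}\varphi)\circ F_t\big)^2\leq\frac{\Var^P_{t,s}(\varphi\circ F_s)}{2(t-s)}=\frac{\Var^Q_{t,s}(\varphi)\circ F_t}{2(t-s)}\leq\sup|\nabla\varphi|^2_{g_s}.
\]
Letting $s\nearrow t$ shows that $\varphi\circ F_t$ is Lipschitz with constant $\sup|\nabla\varphi|_{g_t}$. Hence $F_t$ is $1$-Lipschitz. It is onto, being homotopic to $F_0$.

\emph{Step 3: $F_s$ is almost injective for $s\in\mathcal T$.} Let $K_1,K_2\subset X$ be disjoint compact sets and $K_3=X\setminus(K_1\cup K_2)$. By Step 2,
\[
\vol_s(M)+\vol_s\big(F_s(K_1)\cap F_s(K_2)\big)\leq\sum_{i=1}^3\vol_s(F_s(K_i))\leq\Hm^n_s(X)=\vol_s(M).
\]
The set $Z_s\subset M$ of points with more than one preimage is a countable union of such intersections. So $\vol_s(Z_s)=0$.

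\emph{Step 4: $F_t$ does not decrease distances.} Let $s\in\mathcal T$, $s<t$ and $y\in X$, and put $u=d_s(y,\cdot)$. The function $\varphi(q):=\min\{u(z):F_s(z)=q\}$ is bounded and lower semicontinuous, and $u=\varphi\circ F_s$ outside $F_s^{-1}(Z_s)$. By Steps 1 and 3 this set is $p_{t,s}(x,\cdot)$-null for every $x$. Consequently
\[
P_{t,s}u=(Q_{t,s}\varphi)\circ F_t,\qquad\Var^Q_{t,s}(\varphi)\circ F_t=\Var^P_{t,s}(u)\leq2(t-s),
\]
where we used the right inequality of \eqref{eq:poincare} on $X$. Since $F_t$ is onto, the left inequality on $M$ shows that $Q_{t,s}\varphi$ is $1$-Lipschitz for $g_t$. Thus
\[
P_{t,s}u(x)-P_{t,s}u(y)\leq\rho_t(F_t(x),F_t(y)).
\]
As $s\nearrow t$ in $\mathcal T$ the left side tends to $d_t(x,y)$. Together with Step 2 this shows that $F_t$ is an isometry for $t>0$, and by continuity also for $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Clearly ii) implies i). For the converse let $\kappa>0$ bound $|\sec_{g_t}|$ on $[0,T]$, and divide $[0,T]$ into intervals of length at most $1/(10n\kappa)$. On the first interval, i) and \eqref{eq:main} give equality for a.e.\ $t$. So Theorem \ref{thm:A} provides the isometries $F_t$ there. We use the last of them as the initial map on the second interval, and continue. By the propagator property \eqref{eq:intertwine} holds across the intervals.
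\end{proof}

\subsection{Volume entropy and hyperbolic manifolds}

Let $o$ be a point in the universal cover of a closed Riemannian manifold. The volume entropy $h$ is the infimum of all $\beta>0$ for which $e^{-\beta d(o,\cdot)}$ is integrable over the cover. We use the following theorem of Katok \cite{Kat} ($n=2$) and Besson, Courtois and Gallot \cite{BCG} ($n\geq3$). If $(M,g_0)$ is closed with $\sec\equiv-1$, then every metric $\tilde g$ on $M$ satisfies
\begin{equation}\label{eq:bcg}
h(\tilde g)^n\,\vol(M,\tilde g)\geq(n-1)^n\,\vol(M,g_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We work on the universal cover and on a compact time interval. Fix $\beta_0>h(\tilde g_0)$ and $0<\eps<\beta_0$. In this proof constants may depend on $\beta_0$, $\eps$ and the flow $\tilde g_t$.

Let $x$ lie outside the cut locus of $o$ at time $t$, and let $r=r_t(x)$ be its distance from $o$. Let $J$ be the volume density in polar coordinates along the minimizing unit speed geodesic $\gamma$ from $o$ to $x$. We claim that for $0<b\leq\beta_0$
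\begin{equation}\label{eq:claim}
\log J(r)\geq br\quad\Longrightarrow\quad\partial_tr\geq\frac{b^2}{n-1}\,r-C .
\end{equation}
We may assume $r\geq3$. The mean curvature $H=(\log J)'$ satisfies the Riccati inequality
\[
H'+\frac{H^2}{n-1}\leq-\Ric(\dot\gamma,\dot\gamma).
\]
By comparison $\log J(1)\leq C$, and $H\leq C$ on $[1,r]$. Moreover $H\geq-C$ on $[1,r-1]$, since otherwise $H$ would reach $-\infty$ before $r$. The hypothesis of \eqref{eq:claim} therefore gives $\int_1^{r-1}H\geq br-C$. Using the super-Ricci flow inequality and $H^2\geq2bH-b^2$ we obtain
\[
\partial_tr\geq-\int_0^r\Ric(\dot\gamma,\dot\gamma)\geq\frac1{n-1}\int_1^{r-1}H^2-C\geq\frac{b^2}{n-1}\,r-C .
\]
This proves the claim.

Let $\beta(t)\in(\eps,\beta_0]$ solve $\beta'=-\beta(\beta-\eps)^2/(n-1)$ with $\beta(0)=\beta_0$. Put $w_t(x)=\beta(t)r_t(x)+C_1t$. For large $C_1$, the claim gives $\partial_tw\geq0$ wherever $\log J(r)\geq(\beta-\eps)r$. Let $\Omega_t$ be the remaining part of the complement of the cut locus. We have $|\partial_tw|\leq C(1+r)$, and the volume measures at different times are comparable. So polar coordinates give
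\[
\int_{\Omega_t}|\partial_tw|\,e^{-w}\,d\vol_{\tilde g_0}\leq C\int_0^\infty(1+r)\,e^{-\eps r}\,dr\leq C .
\]
For $L>0$ the function $Z_L(t)=\int(e^{-w_t}-e^{-L})^+\,d\vol_{\tilde g_0}$ is Lipschitz. The cut locus is a null set at each time, so $Z_L'\leq C$ a.e., with $C$ independent of $L$. Also $Z_L(0)$ is bounded in $L$, because $\beta_0>h(\tilde g_0)$. Letting $L\to\infty$ we see that $e^{-w_t}$ is integrable. Hence $h(\tilde g_t)\leq\beta(t)$. As $\eps\to0$ we have $\beta(t)^{-2}\to\beta_0^{-2}+2t/(n-1)$. Letting $\beta_0\searrow h(\tilde g_0)$ proves \eqref{eq:entropy}.

If $g_0$ is hyperbolic and $\tilde g_0\geq g_0$, then $h(\tilde g_0)\leq n-1$. So $h(\tilde g_t)\leq(n-1)(1+2(n-1)t)^{-1/2}$, and \eqref{eq:bcg} gives
\[
\vol(M,\tilde g_t)\geq(1+2(n-1)t)^{n/2}\,\vol(M,g_0)=\vol(M,g_t).\qedhere
\]
\end{proof}

\end{document}
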